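# How many colors does adversarially robust streaming need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algorithm reads the edges of an $n$-vertex graph of maximum degree $\Delta$ and must maintain a proper coloring against an adversary who sees its outputs. With $\tilde O(n)$ memory, it was known that $\tilde\Omega(\Delta^2)$ colors are necessary, that $O(\Delta^3)$ suffice, and that $O(\Delta^{5/2})$ suffice given a random oracle. We determine the exponent in both models. With an oracle, $O(\Delta^{2+\varepsilon})$ colors suffice for every fixed $\varepsilon>0$. Without one, the optimum is $\tilde\Theta(\min\{\Delta^3,\Delta\sqrt n,n\})$. For oracle-free algorithms we determine the whole tradeoff between colors and memory, from $n$ bits upward, up to polylogarithmic factors.

## 1. Introduction

### 1.1 The problem

The vertex set $[n]$ and a degree bound $\Delta<n$ are known in advance. An adversary inserts distinct edges one at a time, keeping all degrees at most $\Delta$. Initially and after each insertion, the algorithm reports a coloring $[n]\to[K]$. The adversary is computationally unbounded and sees all reports, but not the algorithm's memory. The algorithm is *robust with error $\delta$* if, against every adversary, all reports are proper with probability at least $1-\delta$ [BJWY20].

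There are two standard ways to account for randomness.

- An **oracle-free** algorithm with $s$ bits has at most $2^s$ states. Its initialization, its reports and its processing of insertions may all use fresh coins and change the state. It remembers nothing except its state. This is also called the random tape model.
- An **oracle** algorithm may also reread, at no cost in memory, a long random string hidden from the adversary.

The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides powers of $\log n$. "With high probability" (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$.

### 1.2 Previous results

Consider semi-streaming space, that is, $\tilde O(n)$ bits. Against a non-adaptive stream, $\Delta+1$ colors suffice [ACK19]. Deterministic algorithms need $\exp(\Delta^{\Omega(1)})$ colors [ACS22]. The best results for robust algorithms were the following.

- Chakrabarti, Ghosh and Stoeckl [CGS22] proved that $K\le n/2$ colors require $\Omega(n\Delta^2/K)$ bits, even with an oracle. Semi-streaming algorithms therefore need $\tilde\Omega(\Delta^2)$ colors. They asked whether this can be matched.
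- Assadi, Chakrabarti, Ghosh and Stoeckl [ACGS23] gave semi-streaming algorithms with $O(\Delta^{5/2})$ colors using an oracle, and $O(\Delta^3)$ colors without one. With an oracle they also obtained $O(\Delta^2)$ colors in $\tilde O(n\Delta^{1/3})$ space and $O(\Delta^{7/4})$ colors in $\tilde O(n\sqrt\Delta)$ space. They asked where in $[\Delta^2,\Delta^3]$ the truth lies.

Chakrabarti and Stoeckl [CS24] noted that it is open whether robust coloring needs the oracle. Chechik, Chen and Zhang [CCZ26] record that the polynomial gap remained open in 2026.

### 1.3 New results

Write the memory as $\sigma n$ bits, and define
$$
\kappa=\min\left\{n,\ \frac{\Delta^2}{\sigma}+\min\left\{\frac{\Delta^3}{\sigma^3},\ \Delta\sqrt{\frac n\sigma}\right\}\right\}.
$$

**Theorem 1 (lower bound without an oracle).** There is an absolute constant $C$ such that the following holds for $\Delta\ge C\ln n$ and $\sigma\ge1$. Every oracle-free robust algorithm with $\sigma n$ bits and error at most $1/2$ uses $\Omega(\kappa/\log n)$ colors.

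**Theorem 2 (matching algorithm).** For every integer $1\le\sigma\le\Delta$, there is an oracle-free robust algorithm that succeeds w.h.p. and uses $\tilde O(\kappa)$ colors and $\tilde O(\sigma n)$ bits, including all its random bits.

**Theorem 3 (algorithm with an oracle).** For all integers $1\le\sigma\le\Delta$ and $1\le h\le\log n$, there is a robust oracle algorithm that succeeds w.h.p. and uses $\tilde O(\sigma n)$ bits and
$$
\frac{\Delta^{2+1/h}}{\sigma}(\log n)^{O(h)}
$$
colors. The hidden constants do not depend on $h$.

In Theorem 3, take $h=\lceil1/\varepsilon\rceil$ and let $\sigma$ be a large enough power of $\log n$. (If this exceeds $\Delta$, store the graph.) This gives $O(\Delta^{2+\varepsilon})$ colors in semi-streaming space. Alternatively, taking $\sigma=1$ and optimizing $h$ gives $\Delta^2\,2^{O(\sqrt{\log\Delta\log\log n})}$ colors for $\Delta\ge\log n$.

For semi-streaming space and $\Delta\le\sqrt n$, the numbers of colors are as follows.

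| Model | Previous lower bound | Previous upper bound | This paper |
|---|---|---|---|
| Oracle-free | $\tilde\Omega(\Delta^2)$ | $O(\Delta^3)$ | $\tilde\Theta(\min\{\Delta^3,\Delta\sqrt n\})$ |
| Oracle | $\tilde\Omega(\Delta^2)$ | $O(\Delta^{5/2})$ | $O(\Delta^{2+\varepsilon})$ |

Thus for $\Delta\le n^{1/4}$, the optimal exponent is 2 with an oracle and 3 without one. For $\sigma\ge\sqrt\Delta$, the oracle saves at most polylogarithmic factors. For example, $\tilde O(n\sqrt\Delta)$ bits give $\tilde O(\Delta^{3/2})$ colors without it.

We do not determine whether the subpolynomial overhead in Theorem 3 can be made polylogarithmic.

### 1.4 Ideas and credit

We build on two ideas from Stoeckl's work on Missing Item Finding [Sto23].

The first is that *an adversary can gradually learn a secret that has to fit in memory*, so that most stretches of the interaction reveal little about it. We combine this with a sampling argument. If the algorithm's behavior on a random vertex sample reveals little, the adversary can extrapolate it to the whole graph. The proof also uses the monochromatic matchings and avoidance counting of [CGS22], and a mutual-information generalization bound in the style of [XR17].

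The second is the *hidden list*: reveal a random list of candidate outputs one entry at a time, and record only collisions with its unrevealed part. We give each vertex such a list. The difficulty is to keep all vertices on few list positions at once, without reusing an entry and without remembering every used entry. We handle it with online matchings [MRS11], a tree in the style of the q-digest [SBAS04], and the logarithmic method [BS80]. Theorem 2 also uses sketch switching and buffering, as in [BJWY20, CGS22, ACGS23].

## 2. The lower bound

Fix an oracle-free algorithm with $s=\sigma n$ bits, $K$ colors and error at most $1/2$. Extend its transitions arbitrarily to illegal insertions, so that experiments can continue after an error. Let $U$ be the set of vertex pairs; graphs are subsets of $U$. Information is measured in nats. We use the Chernoff bound $\Pr[X\ge t]\le2^{-t}$ for binomial $X$ and $t\ge6\,\mathbb EX$.

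Here is the plan. After a random graph is inserted, the algorithm can vouch for only about a $\sigma/\Delta$ fraction of all pairs as non-edges. By inserting $d$ matchings on a random vertex sample, the adversary learns about a $d/K$ fraction of all pairs that the algorithm relies on. It then makes these pairs unusable by inserting a random subset of them. The degree budget allows about $\Delta/\sigma$ repetitions. Hence $(\Delta/\sigma)(d/K)\lesssim\sigma/\Delta$.

### 2.1 Certified non-edges

The first lemma says that almost every pair that can be safely produced from a small state lies in one small set.

**Lemma 4.** Let $\Gamma,Q\subseteq U$ and $X,W$ be jointly distributed finite random variables, where $X$ takes at most $2^s$ values. Let $\lambda>0$, and suppose that for every fixed $A\subseteq U$,
$$
\mathbb E\left[e^{\lambda|A\cap Q|}\mathbf 1\{A\cap\Gamma=\emptyset\}\mid W\right]\le1. \tag{1}
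$$
Then there is a set $N\subseteq Q$, determined by $(\Gamma,Q,X,W)$, such that $\mathbb E|N|\le2s/\lambda$ and
$$
\mathbb E\left[|(Z\cap Q)\setminus N|\,\mathbf 1\{Z\cap\Gamma=\emptyset\}\right]\le2/\lambda
$$
for every random $Z\subseteq U$ that is conditionally independent of $(\Gamma,Q)$ given $(X,W)$.

*Proof.* Given set-valued functions $f_1,\dots,f_i$ of $(X,W)$, let $A_i$ be the union of those sets $f_l(X,W)$ that are disjoint from $\Gamma$. For each value of $W$, the set $A_i$ has at most $2^{s+i}$ possible values, and it is always disjoint from $\Gamma$. Summing (1) over these values gives $\mathbb Ee^{\lambda|A_i\cap Q|}\le2^{s+i}$. By Jensen's inequality, $\lambda\,\mathbb E|A_i\cap Q|\le s+i$.

Start with no functions. Add one whenever doing so increases $\mathbb E|A_i\cap Q|$ by more than $2/\lambda$. After $i$ steps we have $2i\le s+i$, so the process stops with $i\le s$. Put $N=A_i\cap Q$. Then $\mathbb E|N|\le 2s/\lambda$.

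The stopping rule gives the second inequality for every $Z$ that is a function of $(X,W)$. A conditionally independent $Z$ is a mixture of such functions. ∎

### 2.2 Probes

Let $k\le n/2$ be a positive multiple of $2K$. A *$(k,d)$-probe* chooses a uniformly random sequence $S$ of $k$ distinct vertices and cuts it into consecutive *blocks* of size $2K$. It then repeats the following $d$ times:

> Read the current coloring. In each block, choose by a fixed rule a maximum matching of monochromatic pairs. Insert all these pairs.

Let $Z$ be the set of inserted pairs. Three properties will be used.

- **(P1)** Every pair of $Z$ lies inside a block, and $Z$ has maximum degree at most $d$. Thus $|Z|\le kd/2$.
- **(P2)** If all reports are proper, every inserted pair is a new edge and $|Z|\ge kd/4$. Indeed, each matching leaves at most $K$ vertices of its block unmatched.
- **(P3)** A fixed pair lies inside a block with probability $\frac kn\cdot\frac{2K-1}{n-1}\le2Kk/n^2$.

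**Lemma 5.** Suppose $\Gamma$ and $Q$ are determined before a probe and satisfy (1) with $W$ constant. Then
$$
\mathbb E\left[|Z\cap Q|\,\mathbf 1\{Z\cap\Gamma=\emptyset\}\right]\le\frac{4Kks}{\lambda n^2}+\frac2\lambda .
$$

*Proof.* Apply Lemma 4 with $X$ the state just before the probe. The probe depends on the past only through $X$. The resulting set $N$ is independent of $S$, so (P3) gives $\mathbb E|Z\cap N|\le(2Kk/n^2)(2s/\lambda)$. The pairs outside $N$ contribute at most $2/\lambda$. ∎

This recovers the bound of [CGS22] in the form we need.

**Lemma 6 ([CGS22]).** If $\Delta\ge C\ln n$ for a large enough constant $C$, and $K\le n/4$, then $K=\Omega(\Delta^2/\sigma)$.

*Proof.* Insert a random graph $\Gamma$ with edge probability $p=\Delta/(20n)$. Run one probe with $d=\lfloor\Delta/2\rfloor$ and $n/4\le k\le n/2$. Degrees stay at most $\Delta$ with probability at least $3/4$, so all reports are proper with probability at least $1/4$. Apply (P2) and Lemma 5 with $Q=U$ and $\lambda=p$. Dividing by $kd$ gives $1/16\le(80K\sigma+160)/(\Delta d)$. ∎

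The next lemma lets us extrapolate from a probe to the whole vertex set. For $g>0$, let $\tau_g(F)$ be the least number of vertices whose deletion leaves the graph $F$ with maximum degree at most $g$.

**Lemma 7.** Let $S$ and $Z$ come from a $(k,d)$-probe, and let $F$ be any random graph jointly distributed with them. Then
$$
\mathbb E|Z\cap F|\le d\,I(F;S)+\frac{4kd}{n}\,\mathbb E\tau_g(F)+\frac{8Kkg}{n}.
$$

*Proof.* Let $\mu(F,S)$ be the largest size of a subgraph of $F$ satisfying (P1). Then $|Z\cap F|\le\mu(F,S)$.

First fix $F$ and a deletion set $B$ attaining $\tau_g(F)$. Let $S=(v_1,\dots,v_k)$ be uniform. If $v_i\in B$, put $Y_i=1$. Otherwise put $Y_i=\min\{1,d_i/d\}$, where $d_i$ counts the neighbors of $v_i$ in $F-B$ that occur earlier in its block.

Charge each edge to an endpoint in $B$ if it has one, and to its later endpoint otherwise. This shows $\mu(F,S)\le d\sum_iY_i$.

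Given its predecessors, $v_i$ is uniform on at least $n/2$ vertices. Hence
$$
\mathbb E[Y_i\mid v_1,\dots,v_{i-1}]\le\frac2n\left(\tau_g(F)+\frac{2Kg}d\right).
$$
Since $e^y\le1+2y$ on $[0,1]$, the function
$$
\phi(F,S)=\frac{\mu(F,S)}d-\frac{4k}n\left(\tau_g(F)+\frac{2Kg}d\right)
$$
satisfies $\mathbb E_Se^{\phi(F,S)}\le1$ for every fixed $F$.

The Donsker–Varadhan inequality states that $\mathbb E_P\phi\le D(P\|P')+\ln\mathbb E_{P'}e^\phi$. Take $P$ to be the joint law of $(F,S)$ and $P'$ the product of its marginals. This gives $\mathbb E\phi\le I(F;S)$, as required. ∎

### 2.3 The main argument

**Proposition 8.** There is an absolute constant $c>0$ with the following property. Suppose $\sigma\ge1$, $\Delta^2\le\sigma n$, and $d$ is an integer with
$$
2\sigma\le d\le\min\left\{\frac{c\Delta}{\sigma\ln n},\ \frac{\sigma n}{2K}\right\}.
$$
Then $K\ge c\,d\Delta^2/\sigma^2$.

*Proof.* Fix $\theta=1/2000$. Constants in $O(\cdot)$ may depend on $\theta$ but not on $c$, which we take sufficiently small. The hypotheses give $n>\Delta\ge\sigma/c$. Suppose for contradiction that
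$$
\eta:=\frac{K\sigma^2}{d\Delta^2}<c .
$$
Set
$$
p=\frac{\Delta}{20n},\quad b=\left\lceil\frac{\sigma}{\theta^2p}\right\rceil,\quad q=\frac{\Delta}{20b},\quad k=2K\left\lfloor\frac{s}{2Kd}\right\rfloor,\quad R=\left\lfloor\frac{\Delta}{20\sigma}\right\rfloor,\quad M=Rkd.
$$
The hypotheses imply
$$
2K\le k\le\frac n2,\quad \frac s2\le kd\le s,\quad R\ge\frac{\Delta}{40\sigma},\quad M\ge\frac{n\Delta}{80},\quad \frac{\theta^2\Delta^2}{800\sigma n}\le q\le\theta. \tag{2}
$$

**The experiment.** Let $G$ contain each pair independently with probability $p$. Independently, give each pair $e$ a coin $\xi_e$ that equals 1 with probability $q$. Let $H=\{e\notin G:\xi_e=1\}$. Insert $G$ in a fixed order, and let $X_0$ be the resulting state.

Given $H$, the pairs outside $H$ belong to $G$ independently, each with probability at least $p$. So Lemma 4 applies with $(\Gamma,Q,X,W)=(G,\,U\setminus H,\,X_0,\,H)$ and $\lambda=p$. Fix the resulting set $N=N(G,H,X_0)$. It satisfies $\mathbb E|N|\le2s/p$, and its definition does not depend on the rest of the experiment.

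The *record* consists of all sampled vertex sequences and the ordered lists of edges inserted after $G$, separated by step. Put $Q_0=\emptyset$. For $j=1,\dots,R$, perform three steps.

1. **Probe.** Run a $(k,d)$-probe, obtaining $S_j$ and $Z_j$. Let $T_j^-$ and $T_j$ be the records just before and just after it.
2. **Predict.** Let $\pi_j(e)=\Pr[e\in N\mid T_j]$. Starting from $Q_{j-1}$, scan the other pairs with $\pi_j(e)\ge\theta$ in a fixed order. Add each pair unless this would create a degree above $b$. Call the resulting graph $Q_j$.
3. **Poison.** Insert, in a fixed order, the pairs of $H\cap(Q_j\setminus Q_{j-1})$ that are not in $Z_1\cup\dots\cup Z_j$.

The joint law of $(N,T_j)$ is fixed by the preceding steps. Hence $\pi_j$ and $Q_j$ are well-defined functions of $T_j$.

**The experiment is usually legal.** Fix a vertex.

- Its degree in $G$ is binomial with mean at most $\Delta/20$.
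- Its number of poison edges is dominated by $\mathrm{Bin}(b,q)$, which has mean $\Delta/20$.
- The number of probes containing it is binomial with mean $Rk/n\le\Delta/(20d)$. Each such probe adds at most $d$ to its degree.

So some degree exceeds $\Delta$ with probability at most $3n\,2^{-\Delta/(3d)}\le1/4$.

Poison edges are always new, and probe edges are new as long as the reports are proper. A legal adversary can therefore follow the experiment until a report is improper or a degree is about to exceed $\Delta$. It follows that the event $\mathcal E$ that all reports in the experiment are proper has probability at least $1/4$. By (P2),
$$
\sum_j\mathbb E\big[|Z_j|\,\mathbf 1_{\mathcal E}\big]\ge M/16. \tag{3}
$$
We now cover $Z_j$ by four sets and bound their contributions to (3).

**(i) The pairs in $Z_j\setminus(H\cup N)$.** Given $(X_0,H)$, everything after the insertion of $G$ is independent of $G$. On $\mathcal E$, the sets $Z_j$ are disjoint from one another and from $G$. The defining property of $N$, applied to $\bigcup_jZ_j$, bounds the total contribution by
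$$
2/p\le3200M/\Delta^2=O(c)M.
$$

**(ii) The pairs in $(Z_j\cap H)\setminus Q_{j-1}$.** The experiment needs to inspect $\xi_e$ only when $e$ enters some $Q_i$. So at the end of probe $j$, the coins outside $Q_{j-1}$ are independent of the run so far. The total contribution is at most $qM/2\le\theta M/2$.

**(iii) The pairs in $Z_j\cap Q_{j-1}$.** Let $\Gamma_j$ be the graph inserted before probe $j$. Fix $A\subseteq U$. Exposing the coins in the order in which they are inspected gives the martingale identity
$$
\mathbb E\prod_{e\in A\cap Q_{j-1}}\frac{\mathbf 1\{\xi_e=0\}}{1-q}=1.
$$
Every $e\in Q_{j-1}$ with $\xi_e=1$ belongs to $\Gamma_j$, and $e^q\le1/(1-q)$. Hence $(\Gamma_j,Q_{j-1})$ satisfies (1) with $\lambda=q$ and $W$ constant. By Lemma 5 and (2), the total contribution is at most
$$
M\left(\frac{4K\sigma}{qnd}+\frac2{qkd}\right)\le\frac{3200}{\theta^2}\left(\eta+\frac1{\Delta^2}\right)M=O(c)M.
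$$

**(iv) The pairs in $(Z_j\cap N)\setminus Q_{j-1}$.** This is the part that fails for oracle algorithms.

*The probes reveal little about $N$.* We claim that
$$
\sum_j I(N;T_j\mid T_j^-)\le s. \tag{4}
$$
For a possible record $t$ of $T_j$, let $t^-$ be its part before probe $j$. Since the algorithm uses only its state and fresh coins,
$$
\Pr[G=G',H=H',X_0=x,T_j=t]=\Pr[G=G',H=H',X_0=x]\;\gamma(H',t^-)\;\alpha(x,t).
$$
Here $\gamma\in\{0,1\}$ indicates that the poison lists in $t^-$ are those prescribed by $H'$. The factor $\alpha(x,t)$ is the probability of obtaining the probes recorded in $t$ when the algorithm starts in state $x$ and is fed those poison lists.

So $T_j$ is conditionally independent of $(G,H)$ given $(X_0,T_j^-)$. As $N$ is a function of $(G,H,X_0)$, we get $I(N;T_j\mid T_j^-)\le I(X_0;T_j\mid T_j^-)$. The records are nested, so the right sides sum to at most the entropy of $X_0$. This proves (4).

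*A low-information proxy for the prediction.* Let $r=\lceil\theta^{-2}\ln n\rceil$. Given $T_j$, draw independent samples $N^1,\dots,N^r$ from the conditional law of $N$. Let $F_j$ consist of the pairs outside $Q_{j-1}$ that lie in at least $2\theta r$ samples.

Given $T_j^-$, the graph $F_j$ is a function of the samples, and $S_j$ is a function of $T_j$. Therefore
$$
I(F_j;S_j\mid T_j^-)\le I(N^1,\dots,N^r;T_j\mid T_j^-)\le r\,I(N;T_j\mid T_j^-). \tag{5}
$$
The last step holds because the entropy of the samples is subadditive given $T_j^-$ and additive given $T_j$.

For $e\notin Q_{j-1}$, Hoeffding's inequality gives
$$
\begin{aligned}
\pi_j(e)\ge3\theta&\ \Longrightarrow\ \Pr[e\in F_j\mid T_j]\ge1/2,\\
\pi_j(e)<\theta&\ \Longrightarrow\ \Pr[e\in F_j\mid T_j]\le n^{-2}.
\end{aligned}\tag{6}
$$
The sets $Z_j$ and $Q_{j-1}$ are determined by $T_j$. So the first implication yields
$$
\mathbb E|(Z_j\cap N)\setminus Q_{j-1}|=\mathbb E\sum_{e\in Z_j\setminus Q_{j-1}}\pi_j(e)\le\tfrac32\theta kd+2\,\mathbb E|Z_j\cap F_j|. \tag{7}
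$$

*The proxies are sparse.* The set $Q_j\setminus Q_{j-1}$ is determined by $T_j$, and each of its pairs has $\pi_j(e)\ge\theta$. Summing over $j$ gives $\mathbb E|N\cap Q_R|\ge\theta\,\mathbb E|Q_R|$. Hence
$$
\mathbb E|Q_R|\le\frac{2s}{\theta p}=\frac{40\sigma n^2}{\theta\Delta}. \tag{8}
$$
Put $g=\theta dn/K$. We bound $\tau_g(F_j)$ by deleting vertices in three stages.

- Delete the vertices of degree $b$ in $Q_j$. Their expected number is at most $2\,\mathbb E|Q_R|/b\le4\theta n$.
- Delete one endpoint of every $e\in F_j$ with $\pi_j(e)<\theta$. By (6), this deletes at most one vertex in expectation.
- By the construction of $Q_j$, all remaining pairs of $F_j$ lie in $Q_j\setminus Q_{j-1}$. Delete the vertices whose remaining degree exceeds $g$. There are at most $2|Q_j\setminus Q_{j-1}|/g$ of them.

Thus
$$
\sum_j\mathbb E\tau_g(F_j)\le R(4\theta n+1)+2\,\mathbb E|Q_R|/g. \tag{9}
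$$

*Combining the estimates.* Given $T_j^-$, the sequence $S_j$ is uniform. Apply Lemma 7 conditionally on $T_j^-$, sum over $j$, and use (4), (5) and (9):
$$
\frac1M\sum_j\mathbb E|Z_j\cap F_j|\le\frac{drs}{M}+16\theta+\frac4n+\frac{8\,\mathbb E|Q_R|}{ngR}+8\theta .
$$
By (2), the first term is at most $80r\sigma d/\Delta=O(c)$. The third term is $O(c)$. By (2) and (8), the fourth term is at most $12800\,\eta/\theta^2=O(c)$. With (7), the total contribution of (iv) is at most $(49.5\,\theta+O(c))M$.

**Conclusion.** Adding the four contributions and comparing with (3) gives
$$
\frac1{16}\le50\theta+O(c)=\frac1{40}+O(c).
$$
This is false for small enough $c$. ∎

**Proof of Theorem 1.** We may assume $K\le n/4$. Lemma 6 gives $K=\Omega(\Delta^2/\sigma)$. If $\Delta^2>\sigma n$, then $K=\Omega(n)$ and we are done. Otherwise let
$$
d_0=\min\left\{\frac{c\Delta}{\sigma\ln n},\ \frac{\sigma n}{2K}\right\}.
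$$
We have $K=\Omega(d_0\Delta^2/\sigma^2)$. For $d_0<3\sigma$ this follows from Lemma 6, and for $d_0\ge3\sigma$ from Proposition 8 with $d=\lfloor d_0\rfloor$.

Depending on which term attains the minimum, either $K=\Omega(\Delta^3/(\sigma^3\ln n))$ or $K^2=\Omega(n\Delta^2/\sigma)$. Together with Lemma 6, this proves the theorem. ∎

## 3. The algorithms

Apart from $n,\Delta,\sigma$ and $h$, notation in this section is independent of Section 2. We analyze each algorithm without limits on memory or colors, and show that the claimed limits hold w.h.p. The actual algorithm aborts if a limit is exceeded.

### 3.1 Scheduling positions in hidden lists

A *scheduler* has a label set $\Lambda$ and, for each time $t$, a *menu* $A_t\subseteq\Lambda$ fixed in advance. Its *size* is $|\Lambda|$ and its *width* is $\max_t|A_t|$.

It receives requests $(v,t)$, where the times requested by any one vertex $v$ are strictly increasing. For each vertex, its state determines a set of *fresh* labels, and this set never grows. It must answer $(v,t)$ with a label of $A_t$ that was fresh for $v$ before the request and is not fresh afterwards.

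The first construction is the online matching of Musatov, Romashchenko and Shen.

**Lemma 9 ([MRS11]).** Let $b,T\le n^{O(1)}$ and $\ell=\lfloor\log b\rfloor+1$. For times in $[T]$ and at most $b$ requests per vertex, there is a scheduler of size $2b\ell$ and width $O(\log^2n)$. It uses a random table of $\tilde O(T)$ bits, which w.h.p. works for all request sequences simultaneously. Its state is the list of answers given to each vertex.

*Proof.* For each $t$, let $f(t)$ be the set formed by $\rho=O(\log n)$ independent uniform elements of $[2b]$. Write $f(X)=\bigcup_{t\in X}f(t)$. The probability that some $X$ with $|X|\le b$ has $|f(X)|<|X|$ is at most $\sum_{x\ge1}(2bT\,2^{-\rho})^x$. This is polynomially small for suitable $\rho$. Assume there is no such $X$.

Let $\Lambda=[\ell]\times[2b]$ and $A_t=[\ell]\times f(t)$. A label is fresh for $v$ if it has not been given to $v$. Answer each request with the lexicographically first fresh label in its menu.

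Let $X$ be the set of times of $v$'s requests not answered in rows $1,\dots,i$. Every label in $\{i\}\times f(X)$ has been given to $v$, so at least $|X|$ requests were answered in row $i$. Each row therefore answers at least half the requests that reach it. Since $2^\ell>b$, all requests are answered. ∎

This scheduler remembers every request. The next one remembers only recent requests.

**Lemma 10.** Let $\beta\ge2$ and $P$ be powers of two, let $h\ge0$ be an integer, and assume $(2\beta)^hP\le n^{O(1)}$. Divide the times $[\beta^hP]$ into $\beta^h$ consecutive *epochs* of length $P$. Suppose that

- requests arrive in nondecreasing order of epoch;
- each epoch has at most $W$ requests in total;
- each vertex makes fewer than $\beta^h$ requests.

Then there is a scheduler of size at most $\beta^{h+1}(\log n)^{O(h)}$ and width $(\log n)^{O(h)}$, with $\tilde O(W)$ bits of state. It also reads a random table, which w.h.p. works for all request sequences.

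*Proof.* Fix one table from Lemma 9 with $b=2\beta$ and $T=(2\beta)^hP$. Call that scheduler the *inner* scheduler. Its label set $\Lambda_0$ has size $4\beta\ell$.

We use induction on $h$. For $h=0$ there are no requests, and we take $\Lambda=\emptyset$. For $h\ge1$, take an *outer* scheduler with parameters $h-1$ and $P'=2\beta P$, and with label set $\Lambda'$. Since $(2\beta)^{h-1}P'=T$, the same table serves every level.

*Construction.* Place a complete binary tree over the $P$ times of each epoch. Give a node in epoch $e$ the number $2P(e-1)+i$, where $i$ is its preorder index.

Assign the request $(v,t)$ to the highest node on the path from the root to $t$ that holds fewer than $2\beta$ requests of $v$. Such a node exists, because the leaf $t$ holds none. We say that $v$ *opens* a node when its first request is assigned there.

Nodes receive *names* as follows.

- The root of epoch $e$ has name $e$.
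- When $v$ opens a non-root node, it requests that node's number from the outer scheduler. The answer is the node's name for $v$.

Each node runs its own copy of the inner scheduler on the requests assigned to it. The answer to $(v,t)$ is the pair consisting of the node's name and the inner answer. Thus
$$
\Lambda=([\beta^h]\sqcup\Lambda')\times\Lambda_0 .
$$

*The outer requests are legal.* A vertex opens a node only after opening all its ancestors, and its request times increase. So it opens nodes in increasing order of their numbers.

If a vertex makes $y$ requests in an epoch, it fills at most $y/(2\beta)$ nodes there. Every non-root node it opens is a child of a full node, so it makes at most $y/\beta$ outer requests. Each vertex therefore makes fewer than $\beta^{h-1}$ outer requests in total.

An outer epoch corresponds to $\beta$ consecutive epochs. So outer requests arrive in epoch order, with at most $W$ in each outer epoch.

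*Freshness and memory.* The *current* epoch is that of the latest request, or epoch 1 initially. Declare $(\lambda,i)$ fresh for $v$ if one of the following holds.

1. $\lambda$ is an epoch later than the current one.
2. $\lambda$ is fresh for $v$ in the outer scheduler.
3. $\lambda$ names the current root or a node opened by $v$ in the current epoch, and $i$ has not been given to $v$ at that node.

Distinct nodes opened by $v$ have distinct names. Hence the fresh set never grows, and each answer is fresh before its request and not afterwards.

It suffices to store the outer state and the current epoch's requests, together with their nodes and answers. There are $h=O(\log n)$ levels and labels have $\tilde O(1)$ bits, so the total is $\tilde O(W)$ bits.

*Size and width.* The size satisfies $m_h=(\beta^h+m_{h-1})\,4\beta\ell$, which gives $m_h\le\beta^{h+1}(8\ell)^h$.

At time $t$, the name is either the epoch number or a member of the outer menu of one of the $\log P$ non-root nodes on the path to $t$. Let $A_t$ be the product of this set of names with the inner menu at $t$. The width satisfies $a_h\le(1+a_{h-1}\log P)\cdot O(\log^2n)$, which gives $a_h=(\log n)^{O(h)}$. ∎

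### 3.2 Recoloring a vertex on demand

**Lemma 11.** Let $1\le\sigma\le D\le\Delta$ be integers. An adaptive adversary inserts edges and calls $\mathrm{refresh}(v)$, at most $D$ times for each vertex $v$. With $\tilde O(\sigma n)$ bits, one can w.h.p. maintain a coloring $\chi$, visible to the adversary, with the following property:

> $\chi(u)\ne\chi(v)$ for every edge $uv$ such that $u$ or $v$ has been refreshed since $uv$ arrived.

The number of colors is

- **(a)** $\tilde O(\Delta)$ without an oracle, if $D=\sigma$;
- **(b)** $\Delta D^{1+1/h}(\log n)^{O(h)}/\sigma$ with an oracle, for any integer $1\le h\le\log n$.

*Proof.* Number the refresh calls $t=1,2,\dots$, so that $t\le nD$. Let $2^{j(t)}$ be the largest power of two dividing $t$. At call $t$, we recolor the set $B_t$ of vertices whose most recent refresh lies in $(t-2^{j(t)},t]$. To find $B_t$, we store each vertex's most recent refresh time. Each $v\in B_t$ sends the request $(v,t)$ to a scheduler.

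*Choice of scheduler.* For a fixed value of $j(t)$, these intervals are disjoint. So each vertex makes at most $D^+=D(1+\lceil\log(nD)\rceil)$ requests.

For (a), use Lemma 9 with $b=D^+$ and $T=nD$. The size is $m=\tilde O(\sigma)$ and the width is $a=\tilde O(1)$. The state and the table together take $\tilde O(\sigma n)$ bits.

For (b), use Lemma 10, with its table read from the oracle. Let $P$ be the least power of two with $P\ge n$, and let $\beta$ be the least power of two with $\beta^h>D^+$. Then $\beta\le2(D^+)^{1/h}$, so $(2\beta)^hP\le4^hD^+P\le n^{O(1)}$. Since $|B_t|\le\min\{2^{j(t)},n\}$, an epoch has at most $P(1+\log P)$ requests. The state takes $\tilde O(n)$ bits, the size is $m\le D^{1+1/h}(\log n)^{O(h)}$, and the width is $a=(\log n)^{O(h)}$.

In both cases $m\ge D$.

*The algorithm.* Let $J$ be the least power of two with $J\ge\Delta m/\sigma$. Note that $J\ge\Delta$. Give each vertex $v$ a hidden list $(L_v(\lambda))_{\lambda\in\Lambda}$ of independent uniform elements of $[J]$. In case (a), store the lists explicitly in $\tilde O(\sigma n)$ bits. In case (b), read them from the oracle.

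When an edge $uv$ arrives, store it if $L_u(\lambda)=L_v(\lambda)$ for some label $\lambda$ that is fresh for both $u$ and $v$.

At call $t$, let $\lambda_v$ be the label given to $v\in B_t$. The *conflict graph* consists of all inserted edges $uv$ inside $B_t$ with $\lambda_u=\lambda_v$ and $L_u(\lambda_u)=L_v(\lambda_v)$. Fresh sets never grow, so the common label was fresh for both endpoints when the edge arrived. Thus every edge of the conflict graph has been stored.

Color the conflict graph greedily in a fixed vertex order. For $v\in B_t$, set
$$
\chi(v)=\big(j(t),\ \text{rank of }\lambda_v\text{ in }A_t,\ L_v(\lambda_v),\ \text{greedy color of }v\big).
$$
Vertices that have never been refreshed share one extra color.

*Correctness.* We first show that two vertices with the same first coordinate $j$ were last recolored at the same call. Suppose instead that their last recolorings were at calls $t<t'$, with $j(t)=j(t')=j$. Then $t''=t+2^j$ satisfies $t<t''<t'$ and $j(t'')>j$. So $B_t\subseteq B_{t''}$, contradicting the choice of $t$.

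Now suppose $u$ was refreshed after the edge $uv$ arrived. If $v$ has never been refreshed, their colors differ. Otherwise, suppose the first three coordinates of $\chi(u)$ and $\chi(v)$ agree. Then both vertices were last recolored at the same call, after $uv$ arrived, with the same label and the same list value. The edge was in that conflict graph, so the fourth coordinates differ.

*Independence.* Fix a good scheduler table and the adversary's coins. Call $L_v(\lambda)$ *revealed* once $\lambda$ has been given to $v$. The scheduler never reads the lists. Each conflict graph is determined by the stream and the revealed entries. By induction, the outputs and the stream depend only on entries already revealed. Entries with fresh labels are unrevealed.

*Number of colors.* The entries revealed at call $t$ are independent and uniform given the earlier revealed entries. So each degree in the conflict graph is dominated by $\mathrm{Bin}(\Delta,1/J)$. W.h.p. all these degrees, over all calls, are $O(\log n)$. The number of colors is then $O(aJ\log^2n)$, which gives (a) and (b).

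*Number of stored edges.* Fix a vertex $v$ and expose the list entries in the following order. Expose all of $L_v$ at the start. Expose other entries when they are revealed. In addition, when an edge $uv$ arrives, expose all of $L_u$.

The stream so far, and the storage decisions for all earlier edges at $v$, are determined by the exposed entries. The edge $uv$ arrives only once. So just before $L_u$ is exposed, its entries with fresh labels are still independent and uniform. The conditional probability that $uv$ is stored is therefore at most $m/J\le\sigma/\Delta$.

Hence the stored degree of $v$ is dominated by $\mathrm{Bin}(\Delta,\sigma/\Delta)$. W.h.p. every stored degree is $O(\sigma+\log n)$, so the total memory is $\tilde O(\sigma n)$. ∎

**Proof of Theorem 3.** Use Lemma 11(b) with $D=\Delta$, and refresh one endpoint after each insertion. ∎

### 3.3 The oracle-free algorithm

We need one more ingredient, a form of the sketch switching used in [CGS22, ACGS23]. A *checkpoint* occurs after every $\sigma n$ insertions.

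**Lemma 12.** Against an adaptive adversary, one can w.h.p. output at every checkpoint a proper coloring $\psi$ of the current graph with $\tilde O(\Delta+\Delta^2/\sigma^2)$ colors. This takes $\tilde O(\sigma n)$ bits, including all random bits.

*Proof.* There are at most $R=\lceil\Delta/\sigma\rceil$ checkpoints. Let $J$ be the least power of two with $J\ge\max\{\Delta,\Delta R/\sigma\}$, and let $y=\Theta(\log n)$ be a large enough integer. Choose independent functions $g_1,\dots,g_R:[n]\to[J]$, each from a $(y+1)$-wise independent family. Each takes $O(\log^2n)$ bits.

Store an arriving edge if it is monochromatic under some $g_j$ whose checkpoint has not yet occurred. At checkpoint $j$, all $g_j$-monochromatic edges are stored. Let $\psi(v)$ be the pair consisting of $g_j(v)$ and the color of $v$ in a greedy coloring of these edges.

Fix the adversary's coins. Let $G_j$ be the graph at checkpoint $j$, or the final graph if that checkpoint never occurs. It is determined by $g_1,\dots,g_{j-1}$. Fix $v$, and let $X_j$ count its $g_j$-monochromatic edges in $G_j$. For $i\le y$,
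$$
\mathbb E\left[\binom{X_j}{i}\ \Big|\ g_1,\dots,g_{j-1}\right]\le\binom\Delta iJ^{-i}.
$$
In particular $\Pr[X_j\ge y]\le1/y!$. So w.h.p. $Jy$ colors suffice at every checkpoint.

Vandermonde's identity and iterated conditioning give
$$
\mathbb E\binom{X_1+\dots+X_R}{y}\le\binom{\Delta R}{y}J^{-y}\le\left(\frac{e\sigma}y\right)^y .
$$
For $x=\max\{y,\lceil2e\sigma\rceil\}$, Markov's inequality and $\binom xy\ge(x/y)^y$ give $\Pr[\sum_jX_j\ge x]\le2^{-y}$. The stored degree of $v$ is at most $\sum_jX_j$, which proves the memory bound. ∎

**Proof of Theorem 2.** Run the algorithm of Lemma 12, with $\psi$ constant before the first checkpoint. Fix an integer $d\ge1$, and maintain a buffer of edges as follows.

- Add each arriving edge to the buffer.
- Whenever a vertex has buffer degree $d$, *mark* it and remove its edges from the buffer. A vertex may be marked repeatedly.
- At each checkpoint, empty the buffer and unmark all vertices.

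Whenever a report is due, the buffer has at most $\sigma n$ edges and maximum degree below $d$. Let $\varphi$ be a greedy $d$-coloring of it.

Give each unmarked vertex $v$ the color $(\psi(v),\varphi(v))$. An edge between unmarked vertices either was present at the last checkpoint or is still in the buffer, so it is properly colored. Marked vertices use a disjoint palette, in one of two ways.

*First method.* Take $d=\lceil\Delta/\sigma\rceil$. Feed all edges to the structure of Lemma 11(a), and refresh a vertex each time it is marked. Each marking removes $d$ of its edges, so a vertex is refreshed at most $\sigma$ times. Give a marked vertex $v$ the color $(\chi(v),\varphi(v))$.

Consider an edge between marked vertices that is no longer in the buffer. Either it was removed when an endpoint was marked, or it was removed at a checkpoint and both endpoints were marked later. In both cases an endpoint was refreshed after the edge arrived, so $\chi$ separates the endpoints.

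The two structures use independent randomness. In the analysis of each, the rest of the algorithm can be regarded as part of the adversary. The number of colors is
$$
d\cdot\tilde O\left(\Delta+\frac{\Delta^2}{\sigma^2}\right)=\tilde O\left(\frac{\Delta^2}\sigma+\frac{\Delta^3}{\sigma^3}\right).
$$
For $\sigma\ge\sqrt\Delta$, this is already $\tilde O(\Delta^2/\sigma)$.

*Second method, for $\sigma<\sqrt\Delta$.* Give each marked vertex its own color. At most $\sigma n/d$ vertices are marked between consecutive checkpoints. With $d=\lceil\sigma\sqrt{\sigma n}/\Delta\rceil$, the number of colors is
$$
\tilde O\left(\frac{d\Delta^2}{\sigma^2}\right)+\frac{\sigma n}d=\tilde O\left(\frac{\Delta^2}{\sigma^2}+\Delta\sqrt{\frac n\sigma}\right).
$$

Both methods use $\tilde O(\sigma n)$ bits. Taking the best of these and the trivial $n$-coloring gives $\tilde O(\kappa)$ colors. ∎
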